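\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Entropy and the Singular Strata of Harmonic Maps]{Entropy and the Singular Strata of Stationary and Minimizing Harmonic Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Naber and Valtorta proved that the quantitative strata of a stationary harmonic map $f:B_2(p)\subseteq M^n\to N$ satisfy $\Vol(B_r\,S^k_{\epsilon,r})\le C_\epsilon r^{n-k}$, that each stratum $S^k(f)$ is $k$-rectifiable, and that at $k$-a.e.\ point of $S^k(f)$ all tangent maps share one $k$-plane of symmetry. We give a short proof of these statements. It uses no Reifenberg type theorem, no induction on scales or on energy, and no defect measures.

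We choose a random point in a net of the stratum and add Gaussian noise. The entropy of the point is an integral over scales of $\tr(2\Sigma-\Sigma^2)$, where $\Sigma$ is a normalized conditional covariance. Each of the $k$ largest eigenvalues of $\Sigma$ contributes at most $1$, and the monotonicity formula bounds the total contribution of the others. This gives the volume estimate, and also a packing estimate. Rectifiability follows by applying the packing estimate to a linear image of the stratum. The constant $C_\epsilon$ is explicit and does not depend on the target.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider a stationary harmonic map $f:B_2(p)\subseteq M\to N$, where $M$ is a Riemannian manifold of dimension $n\ge2$ and $N$ is a closed manifold, isometrically embedded in a Euclidean space. Points of the domain are sorted by the symmetries of their tangent maps into the strata
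\begin{equation}\label{e:strata}
S^k(f)\equiv\{x\in B_1(p):\ f\text{ has no $(k+1)$-symmetric tangent map at }x\}.
\end{equation}
The bound $\dim S^k\le k$ goes back to Schoen and Uhlenbeck \cite{SU82}. Simon \cite{Sim95} showed that the singular set of a minimizer into an analytic target is rectifiable. Cheeger and Naber \cite{CN13} studied effective versions of the strata, and bounded the volume of their $r$-neighborhoods by $C_\eta r^{n-k-\eta}$ for every $\eta>0$. Naber and Valtorta \cite{NV17} removed the loss $\eta$ and proved that all the strata are rectifiable. The purpose of this paper is to give a simpler proof of their theorem.

We use the definitions of \cite{NV17}. Write $f_x\equiv f\circ\exp_x$, and let $B_r(S)$ be the $r$-neighborhood of a set $S$.

\begin{definition}
A measurable map $h:\R^n\to N$ is \emph{$k$-symmetric} with respect to a $k$-dimensional subspace $V$ if $h(\lambda w+v)=h(w)$ for all $w\in\R^n$, $\lambda>0$ and $v\in V$. A ball $B_s(x)$ with $s<\inj(x)$ is \emph{$(k,\epsilon)$-symmetric} if $\fint_{B_s(x)}|f-h\circ\exp_x^{-1}|^2<\epsilon$ for some $k$-symmetric $h:T_xM\to N$.
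\end{definition}

\begin{definition}
For $\epsilon,r>0$ the \emph{quantitative strata} of $f$ are
\begin{align*}
S^k_{\epsilon,r}(f)&\equiv\{x\in B_1(p):\ B_s(x)\text{ fails to be $(k+1,\epsilon)$-symmetric for every }s\in[r,1)\},\\
S^k_\epsilon(f)&\equiv\bigcap_{r>0}S^k_{\epsilon,r}(f).
\end{align*}
\end{definition}

\subsection{Results for Stationary Harmonic Maps}

Our standing assumptions are
\begin{equation}\label{e:bounds}
|\sec_{B_2(p)}|\le K_M,\qquad \inj(B_2(p))\ge K_M^{-1},\qquad \fint_{B_2(p)}|\nabla f|^2\le\Lambda .
\end{equation}
The following three theorems are the main results of \cite{NV17}. We prove them with
\begin{equation}\label{e:constant}
C_\epsilon=\exp\exp\big(C(n,K_M)(1+\Lambda/\epsilon)\big).
\end{equation}

\begin{theorem}[Volume of the $(\epsilon,r)$-Strata]\label{t:volume}
If $f:B_2(p)\to N$ is a stationary harmonic map and \eqref{e:bounds} holds, then for all $\epsilon>0$ and $0<r\le1$,
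\[
\Vol\big(B_r(S^k_{\epsilon,r}(f))\big)\le C_\epsilon r^{n-k}.
\]
\end{theorem}

\begin{theorem}[Structure of the $\epsilon$-Strata]\label{t:eps}
Under the same assumptions:
\begin{enumerate}
\item $\Vol(B_r(S^k_\epsilon(f)))\le C_\epsilon r^{n-k}$ for $0<r\le1$, and $\cH^k(S^k_\epsilon(f))\le C_\epsilon$.
\item Disjoint balls $B_{r_i}(x_i)$ with $x_i\in S^k_\epsilon(f)$ and $r_i\le 1$ satisfy $\sum r_i^k\le C_\epsilon$.
\item $S^k_\epsilon(f)$ is $k$-rectifiable.
\item At $\cH^k$-a.e.\ $x\in S^k_\epsilon(f)$, exactly one $k$-plane $V\subseteq T_xM$ has the property that all tangent maps at $x$ are $k$-symmetric with respect to $V$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Structure of the Classical Strata]\label{t:classical}
Under the same assumptions, conclusions (3) and (4) of Theorem \ref{t:eps} hold for $S^k(f)$.
\end{theorem}

\begin{remark}
The constant in \cite{NV17} comes from compactness arguments and also depends on the geometry of $N$.
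\end{remark}

\begin{remark}
The case $k=n$ is trivial, since tangent maps are constant at Lebesgue points of $|\nabla f|^2$. We assume $0\le k\le n-1$ throughout.
\end{remark}

\subsection{Results for Minimizing Harmonic Maps}

As in \cite{NV17}, the sharp estimates for minimizers follow from the above and a known $\epsilon$-regularity theorem. Let $S(f)$ be the singular set. The regularity scale $r_f(x)$ is the largest $r\le1$ with $\sup_{B_r(x)}|\nabla f|\le r^{-1}$, and is $0$ if there is no such $r$. Let $K_N$ bound the dimension, curvature, diameter and inverse injectivity radius of $N$.

\begin{theorem}[Estimates for Minimizers]\label{t:min}
Let $n\ge3$, and let $f:B_2(p)\to N$ be a minimizing harmonic map for which \eqref{e:bounds} holds. Then $S(f)\cap B_1(p)$ is $(n-3)$-rectifiable, and there is $C=C(n,K_M,K_N,\Lambda)$ such that $\cH^{n-3}(S(f)\cap B_1(p))\le C$ and
\[
\Vol\{x\in B_1(p):r_f(x)<r\}\le Cr^3\qquad\text{for all }r>0.
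\]
The same bound holds for $B_r(S(f))\cap B_1(p)$ and for $\{|\nabla f|>r^{-1}\}\cap B_1(p)$. In particular $|\nabla f|$ is bounded in weak $L^3$.
\end{theorem}

\subsection{Outline of Proofs and Techniques}

The proof in \cite{NV17} has three parts. An $L^2$-approximation theorem bounds the Jones numbers of a measure on the stratum by the drop of the normalized energy. Reifenberg type theorems, proved by building a sequence of approximating manifolds, turn bounds on Jones numbers into mass bounds and rectifiability. An inductive covering supplies the smallness and the a priori mass bounds needed to join these two.

The covering was considerably simplified in \cite{NV18}. The second part was streamlined and extended in \cite{Mis18,ENV25,Nab18}, and for rectifiability one may use \cite{AT15} instead. The simplest proof known to us combines \cite{NV18} with these results, and it keeps all three parts. Reifenberg constructions also underlie recent extensions such as \cite{Koi26}. Here we keep the idea behind the first part, and replace the other two by an identity for the heat equation. The general Reifenberg theorems of \cite{NV17} are neither used nor reproved.

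Suppose that $M=\R^n$. Two properties of a point $x\in S^k_{\epsilon,r}$ drive the argument:
\begin{enumerate}
\item[(a)] The radial energy $\int|df_z(z-x)|^2|z-x|^{-n}\,dz$ is at most $C\Lambda$. This is the monotonicity formula.
\item[(b)] For $r\lesssim s\lesssim1$, the quadratic form $v\mapsto s^{2-n}\int_{B_s(x)}|df(v)|^2$ has at most $k$ eigenvalues below a fixed $\delta>0$. This comes from a Poincar\'e inequality.
\end{enumerate}
Let $X$ be uniformly distributed on $\ell$ points of the stratum which are $r$-separated. Let $Z$ be an independent standard Gaussian vector, and let $s^2\Sigma_s$ be the covariance of $X$ given $X+sZ$. Then
\begin{equation}\label{e:outline}
\log\ell=\int_0^\infty\E\tr(2\Sigma_s-\Sigma_s^2)\,\frac{ds}s .
\end{equation}
The scales outside $[r,1]$ contribute a bounded amount. Since $2\sigma-\sigma^2\le1$, the $k$ largest eigenvalues of $\Sigma_s$ contribute at most $k\log(1/r)$ on $[r,1]$. The sum of the other eigenvalues is a squared Jones number of the conditional law of $X$, and by (a) and (b) its total contribution is at most $C\Lambda/\delta$. Hence $\ell\le Ce^{C\Lambda/\delta}r^{-k}$, which is Theorem \ref{t:volume}. The conditional laws are probability measures, so no a priori mass bound is needed. The errors simply add up in the exponent, so no smallness is needed.

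A nonuniform law for $X$ gives the packing estimate. For rectifiability, we pass to a small ball in which the radial energies are tiny, and stretch the directions normal to an approximating plane by a large factor. The packing estimate holds for the stretched set with a constant independent of that factor. This forces most of the set onto one Lipschitz graph.

Several ingredients are borrowed. The identity \eqref{e:outline} combines de Bruijn's identity \cite{Sta59} with the formula for the derivative of the Fisher information \cite{BE85}. These are the two formulas in Villani's proof \cite{Vil00} of Costa's concavity theorem \cite{Cos85}. Their expression through conditional covariances is standard in estimation theory \cite{GSV05,GWSV11}, where they have been related to the dimension of a measure \cite{WV11}, and the same covariances appear in stochastic localization \cite{Eld13}. Lemma \ref{l:L2} is a Gaussian version of the center of mass computation of \cite[Section 7]{NV17}. The averaging over scales that gives (b) follows \cite{CN13}. The use of cones and thin slabs in Lemma \ref{l:graph} is in the tradition of Besicovitch, Marstrand and Mattila \cite[Chapters 15 and 16]{Mat95}. What appears to be new is the use of \eqref{e:outline} for sharp packing bounds, and the deduction of rectifiability from them by stretching.

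Section \ref{s:prelim} lists the classical results that we quote. Sections \ref{s:euclid}--\ref{s:rect} are Euclidean and do not involve harmonic maps. Section \ref{s:symmetry} verifies (a) and (b) on a curved domain, and the last two sections deduce the main theorems.

\section{Preliminaries}\label{s:prelim}

In Sections \ref{s:euclid}--\ref{s:rect} the letters $C,c$ denote positive constants depending only on $n$. Elsewhere they may also depend on $K_M$.

\subsection{Stationary Harmonic Maps and Monotonicity}

Fix $\rho_0=\rho_0(n,K_M)<1/10$ so small that, for $x\in B_{3/2}(p)$, the map $\exp_x$ is a $2$-bi-Lipschitz diffeomorphism onto $B_{4\rho_0}(x)$. On this ball put $d_x\equiv d(x,\cdot)$ and $\xi_x\equiv d_x\nabla d_x$. Hessian comparison gives $|\nabla\xi_x-\mathrm{Id}|\le Cd_x^2$.

Let $\theta_s(x)\equiv s^{2-n}\int_{B_s(x)}|\nabla f|^2$. A stationary map is critical under variations of the domain. Using radial cutoffs of $\xi_x$ as variations gives the monotonicity formula \cite{Pri83}: for $x\in B_1(p)$ and a.e.\ $s\le\rho_0$,
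\[
\Big|\frac d{ds}\theta_s(x)-2s^{-n}\int_{\partial B_s(x)}|df(\xi_x)|^2\Big|\le Cs\,\theta_s(x).
\]
Since $\Vol(B_2(p))\le C$, we have $\theta_{\rho_0}(x)\le C\Lambda$, and integration gives
\begin{equation}\label{e:mono}
\sup_{s\le\rho_0}\theta_s(x)\le C\Lambda,\qquad
\int_{B_{\rho_0}(x)}\frac{|df(\xi_x)|^2+d_x^4|\nabla f|^2}{d_x^{\,n}}\le C\Lambda .
\end{equation}
The term containing $d_x^4$ is handled by summing the first bound over dyadic annuli. This is all that Theorems \ref{t:volume}--\ref{t:classical} use about $f$. By Fubini's theorem,
\begin{equation}\label{e:W}
W_t(x)\equiv t^{-n}\int_{B_{2t}(x)}|df(\xi_x)|^2+\Lambda t^2
\qquad\text{satisfies}\qquad\int_0^{\rho_0/2}W_t(x)\,\frac{dt}t\le C\Lambda .
\end{equation}

A \emph{tangent map} at $x$ is an $L^2_{loc}$ limit of maps $f_x(s_i\,\cdot)$ with $s_i\to0$. By \eqref{e:mono} these maps are bounded in $W^{1,2}_{loc}$, and their radial derivatives $w\cdot\nabla$ tend to zero in $L^2_{loc}$. So every sequence $s_i\to0$ has a subsequence which produces a tangent map, and every tangent map is $0$-symmetric. Maps that agree almost everywhere are identified.

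\subsection{Rectifiable Sets}\label{ss:gmt}

A set is $k$-rectifiable if countably many Lipschitz images of $\R^k$ cover it up to an $\cH^k$-null set. Let $k\ge1$ and let $F\subseteq\R^n$ be compact with $\cH^k(F)<\infty$. Besides Egorov's theorem and the $5r$-covering lemma, we use three textbook facts.
\begin{enumerate}
\item[(F1)] For $\cH^k$-a.e.\ $x\in F$ we have $\limsup_{t\to0}t^{-k}\cH^k(F\cap B_t(x))>c(n)$ \cite[Theorem 6.2]{Mat95}.
\item[(F2)] If $F$ is not $k$-rectifiable, it has a compact subset of positive measure which meets every $k$-rectifiable set in a null set \cite[Theorem 15.6]{Mat95}.
\item[(F3)] If $F$ is $k$-rectifiable, then for $\cH^k$-a.e.\ $x\in F$ there is a $k$-dimensional subspace $V$ such that $\cH^k|_{(F-x)/s}$ converges weakly to $\cH^k|_V$ as $s\to0$ \cite[Theorem 2.83]{AFP00}. In particular $\dist(v,(F-x)/s)\to0$ for each $v\in V$.
\end{enumerate}

\subsection{\texorpdfstring{$\epsilon$}{Epsilon}-Regularity for Minimizers}

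The next result is needed only for Theorem \ref{t:min}. It is due to Cheeger and Naber, and rests on \cite{SU82}. We state it in rescaled form, with the dependence of constants recorded in \cite[Section 2.4]{NV17}.

\begin{theorem}[\cite{CN13}]\label{t:epsreg}
There are $\epsilon_0>0$ and $s_0\in(0,\rho_0)$, depending on $n,K_M,K_N,\Lambda$, with the following property. If $f$ is minimizing, \eqref{e:bounds} holds, $x\in B_1(p)$, $s\le s_0$, and $B_{2s}(x)$ is $(n-2,\epsilon_0)$-symmetric, then $r_f(x)\ge s$.
\end{theorem}

\section{The Packing and Rectifiability Theorems}\label{s:euclid}

Let $z\mapsto A_z$ be an integrable field of nonnegative quadratic forms on $\R^n$. In the application $A_z(v)$ will be a multiple of $|df_z(v)|^2$, written in a chart. Set
\[
Q_{x,s}(v)\equiv s^{2-n}\int_{B_s(x)}A_z(v)\,dz,\qquad
R_s(x)\equiv\int_{B_s(x)}\frac{A_z(z-x)}{|z-x|^n}\,dz,\qquad R(x)\equiv R_\infty(x).
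\]

\begin{definition}
A point $x$ is \emph{$k$-nondegenerate at scale $s$} if there is a $k$-dimensional subspace $L_{x,s}$ such that
\begin{equation}\label{e:nondeg}
\dist(v,L_{x,s})^2\le Q_{x,s}(v)\qquad\text{for all }v\in\R^n.
\end{equation}
\end{definition}

Replacing $A_z$ by $\rho^2A_{a+\rho z}$ replaces $Q_{x,s}$ and $R_s(x)$ by $Q_{a+\rho x,\rho s}$ and $R_{\rho s}(a+\rho x)$. We may therefore translate and dilate freely.

\begin{theorem}[Packing]\label{t:packing}
Let $0<r\le\rho$, and let $\{x_1,\dots,x_\ell\}\subseteq\R^n$ have diameter at most $\rho$. Suppose that each $x_i$ satisfies $R(x_i)\le\Gamma$ and is $k$-nondegenerate at all scales in $[r,\rho]$. If $r_i\in[r,\rho]$ and $|x_i-x_j|\ge r_i$ whenever $j\ne i$, then
\[
\sum_i r_i^k\le e^{C(1+\Gamma)}\rho^k .
\]
\end{theorem}

\begin{theorem}[Rectifiability]\label{t:rect}
Let $E\subseteq\R^n$ have diameter at most $\rho$. Suppose that each $x\in E$ satisfies $R(x)\le\Gamma$ and is $k$-nondegenerate at all scales in $(0,\rho]$. Then:
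\begin{enumerate}
\item $\cH^k(E)\le e^{C(1+\Gamma)}\rho^k$.
\item $E$ is $k$-rectifiable.
\item For $\cH^k$-a.e.\ $x\in E$ with $\sup_{s\le\rho}\tr Q_{x,s}<\infty$, there is a $k$-dimensional subspace $V$ such that $Q_{x,s}(v)\to0$ as $s\to0$ for all $v\in V$.
\end{enumerate}
\end{theorem}

\section{The Entropy Identity}\label{s:entropy}

Let $x_1,\dots,x_\ell\in\R^n$ satisfy $r\le|x_i-x_j|\le1$ for $i\ne j$, where $0<r\le1$. Let $X$ be a random point which equals $x_i$ with probability $p_i>0$. Its entropy is $H(\mathbf p)\equiv-\sum p_i\log p_i$. Let $Z$ be a standard Gaussian vector in $\R^n$, independent of $X$, and put $Y_s\equiv X+sZ$. The same $Z$ is used for all $s>0$.

With $t=s^2$, the density of $Y_s$ is
\[
u(y,t)=\sum_ip_iG_t(y-x_i),\qquad G_t(y)=(2\pi t)^{-n/2}e^{-|y|^2/2t},
\]
and $\partial_tu=\frac12\Delta u$. The conditional law of $X$ given $Y_s=y$, its mean, and its normalized covariance are
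\[
w_i(y)\equiv\frac{p_iG_t(y-x_i)}{u(y,t)},\qquad \bar x(y)\equiv\sum_iw_ix_i,\qquad
\Sigma_s(y)\equiv s^{-2}\sum_iw_i\,(x_i-\bar x)\otimes(x_i-\bar x).
\]
Inside an expectation $\Sigma_s$ means $\Sigma_s(Y_s)$. We will use two elementary facts. For every nonnegative function $\Psi$, nonnegative quadratic form $q$, and point $a\in\R^n$,
\begin{gather}
\E\sum_iw_i(Y_s)\Psi(x_i,Y_s)=\E\,\Psi(X,Y_s),\label{e:tower}\\
\sum_iw_i\,q(x_i-\bar x)\le\sum_iw_i\,q(x_i-a).\label{e:mean}
\end{gather}

Let $\pi(y)$ be the point $x_i$ nearest to $y$, with ties broken by the index. Since $|\pi(Y_s)-Y_s|\le|X-Y_s|$,
\begin{equation}\label{e:nearest}
|\pi(Y_s)-X|\le2s|Z|.
\end{equation}
In particular $\pi(Y_s)=X$ unless $2s|Z|\ge r$. Taking $a=\pi(y)$ in \eqref{e:mean}, we get
\[
\E\tr\Sigma_s\le s^{-2}\,\E|X-\pi(Y_s)|^2\le4\,\E\big[|Z|^2\mathbf 1_{2s|Z|\ge r}\big]\le\frac{8s}r\,\E|Z|^3 .
\]
Together with the bound on the diameter, this gives
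\begin{equation}\label{e:tails}
\E\tr\Sigma_s\le\min\{Cs/r,\ s^{-2}\}.
\end{equation}

\begin{lemma}[Entropy Identity]\label{l:entropy}
We have $\displaystyle H(\mathbf p)=\int_0^\infty\E\tr(2\Sigma_s-\Sigma_s^2)\,\frac{ds}s$.
\end{lemma}

\begin{proof}
Let $\psi=\log u$. Differentiation gives $t\nabla\psi=\bar x-y$ and $t\nabla w_i=w_i(x_i-\bar x)$, so that
\begin{equation}\label{e:hessian}
t\nabla^2\psi=\Sigma_s-\mathrm{Id}.
\end{equation}
These formulas also show that $\psi$ and its derivatives grow at most polynomially in $y$, locally uniformly in $t$. As $u$ has Gaussian decay, we may differentiate under the integral sign and integrate by parts.

Put $h(t)=-\int u\psi$ and $J(t)=\int u|\nabla\psi|^2=-\int u\Delta\psi$. Then $h'=J/2$. Using $2\partial_t\psi=\Delta\psi+|\nabla\psi|^2$, $u\nabla\psi=\nabla u$, and Bochner's formula, we find
\begin{align*}
J'&=\int\tfrac12\Delta u\,|\nabla\psi|^2+u\big\langle\nabla\psi,\nabla\Delta\psi+\nabla|\nabla\psi|^2\big\rangle\\
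&=\int u\Big(\langle\nabla\psi,\nabla\Delta\psi\rangle-\tfrac12\Delta|\nabla\psi|^2\Big)=-\int u|\nabla^2\psi|^2 .
\end{align*}
Consider $\Phi(t)\equiv h-\frac n2\log(2\pi et)+\frac12(n-tJ)$. By \eqref{e:hessian},
\[
-2t\,\Phi'=n+t^2J'=n-\E|\Sigma_s-\mathrm{Id}|^2=\E\tr(2\Sigma_s-\Sigma_s^2).
\]
Since $dt/2t=ds/s$, it remains to find the limits of $\Phi$ at $0$ and $\infty$.

By \eqref{e:hessian}, $n-tJ=\E\tr\Sigma_s$. Also $h-\frac n2\log(2\pi et)=\E\log\big(G_t(Y_s-X)/u(Y_s,t)\big)$, and the quotient equals $w_i(Y_s)/p_i$ when $X=x_i$. So \eqref{e:tower} gives
\[
\Phi=H(\mathbf p)-\E\,H(\mathbf w(Y_s))+\tfrac12\E\tr\Sigma_s ,\qquad \mathbf w=(w_1,\dots,w_\ell).
\]
For fixed $X$ and $Z$, the vector $\mathbf w(X+sZ)$ tends to the point mass at $X$ as $s\to0$, and to $\mathbf p$ as $s\to\infty$. Its entropy lies in $[0,\log\ell]$. Bounded convergence and \eqref{e:tails} now give $\Phi(0+)=H(\mathbf p)$ and $\Phi(\infty)=0$.
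\end{proof}

\section{Proof of Theorem \ref{t:packing}: The Packing Estimate}\label{s:packing}

We keep the notation of Section \ref{s:entropy}. Assume in addition that each $x_i$ satisfies $R(x_i)\le\Gamma$ and is $k$-nondegenerate at all scales in $[r,1]$.

\subsection{\texorpdfstring{$L^2$}{L2}-Approximation of the Conditional Laws}

Let $\sigma_1\ge\dots\ge\sigma_n\ge0$ be the eigenvalues of $\Sigma_s(y)$, and set
\[
\beta_s^2(y)\equiv\sigma_{k+1}+\dots+\sigma_n=\min_L\ s^{-2}\sum_iw_i\dist(x_i-\bar x,L)^2,
\]
where $L$ ranges over the $k$-dimensional subspaces.

\begin{lemma}\label{l:L2}
We have $\displaystyle\int_r^1\E\,\beta_s^2(Y_s)\,\frac{ds}s\le C\,\Gamma$.
\end{lemma}

\begin{proof}
Fix $y$ and $s\in[r,1]$, and take $L=L_{\pi(y),s}$. Apply first \eqref{e:nondeg}, and then \eqref{e:mean} with $q=A_z$ and $a=z$:
\[
\beta_s^2(y)\le s^{-n}\int_{B_s(\pi(y))}\sum_iw_iA_z(x_i-\bar x)\,dz
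\le s^{-n}\int_{B_s(\pi(y))}\sum_iw_iA_z(x_i-z)\,dz .
\]
Put $y=Y_s$ and take expectations. By \eqref{e:tower} and \eqref{e:nearest},
\[
\E\,\beta_s^2(Y_s)\le s^{-n}\,\E\int_{B_s(\pi(Y_s))}A_z(z-X)\,dz
\le s^{-n}\,\E\int_{|z-X|\le s(1+2|Z|)}A_z(z-X)\,dz .
\]
Now integrate in $s$ with $X$, $Z$ and $z$ fixed. Since $\int_b^\infty s^{-n-1}ds=b^{-n}/n$, we obtain
\[
\int_r^1\E\,\beta_s^2(Y_s)\,\frac{ds}s\le\frac1n\,\E\big[(1+2|Z|)^nR(X)\big]\le C\,\Gamma.\qedhere
\]
\end{proof}

Every $\sigma\ge0$ satisfies $2\sigma-\sigma^2\le\min\{1,2\sigma\}$, and therefore
\[
\tr(2\Sigma_s-\Sigma_s^2)\le\min\{k,2\tr\Sigma_s\}+2\beta_s^2 .
\]
We insert this in Lemma \ref{l:entropy} for $s\in[r,1]$. On the other scales we use the bound $2\tr\Sigma_s$ and \eqref{e:tails}. By Lemma \ref{l:L2} we arrive at the central estimate of the paper:
\begin{equation}\label{e:main}
H(\mathbf p)\le C(1+\Gamma)+\E\int_r^1\min\{k,2\tr\Sigma_s\}\,\frac{ds}s .
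\end{equation}

\subsection{Equal Radii}

Suppose that all $r_i$ in Theorem \ref{t:packing} are equal to $r$. Dilate so that $\rho=1$, and take $p_i=1/\ell$. Then \eqref{e:main} gives
\[
\log\ell\le C(1+\Gamma)+k\log(1/r),
\]
which is the assertion. This case suffices for Theorem \ref{t:volume}.

\subsection{Arbitrary Radii}

We will take $p_i$ proportional to $r_i^k$, and show that when $X=x_i$ the scales well below $r_i$ contribute little to \eqref{e:main}.

We may assume $\ell\ge2$. Among the sets $I$ of at least two indices, choose one which maximizes $\sum_{i\in I}r_i^k/(\diam\{x_i\}_{i\in I})^k$, and call the maximum $\mu$. It is enough to prove $\log\mu\le C(1+\Gamma)$, so assume $\mu\ge1$. Discard the indices outside $I$, and dilate so that the remaining points have diameter $1$. The assumptions of this section then hold, with $r\le r_i\le1$ and $\sum r_i^k=\mu$. Taking $p_i=r_i^k/\mu$, we have
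\begin{equation}\label{e:Hp}
H(\mathbf p)=\log\mu+k\sum_ip_i\log(1/r_i).
\end{equation}

Write $d_{ij}=|x_i-x_j|$. By maximality, $\sum_{j:\,0<d_{ij}\le b}p_j\le(2b)^k$ for all $i$ and $b>0$. Indeed, if the sum is not empty, its indices together with $i$ form a competitor of diameter at most $2b$. Since $d_{ij}\ge r_i$, summing over dyadic annuli gives
\begin{equation}\label{e:annuli}
\sum_{j\ne i}p_jd_{ij}^{-2n}\le Cr_i^{k-2n}=C\mu\,p_ir_i^{-2n}.
\end{equation}

Fix the values $X=x_i$ and $Z$, and put
\[
\tau\equiv\frac{r_i\,\mu^{-1/(2n)}}{4(1+|Z|)}\le1 .
\]
For $s\le\tau$ and $j\ne i$ we have $|Y_s-x_i|\le r_i/4\le d_{ij}/4$. Hence $|Y_s-x_j|^2-|Y_s-x_i|^2\ge d_{ij}^2/2$, and
\[
w_j(Y_s)\le\frac{w_j(Y_s)}{w_i(Y_s)}\le\frac{p_j}{p_i}\,e^{-d_{ij}^2/4s^2}.
\]
Use \eqref{e:mean} with $a=x_i$, then the inequality $b^2e^{-b^2/4}\le Cb^{-2n}$, and then \eqref{e:annuli}:
\[
\tr\Sigma_s(Y_s)\le\sum_{j\ne i}\frac{p_j}{p_i}\,\frac{d_{ij}^2}{s^2}\,e^{-d_{ij}^2/4s^2}\le C\mu\Big(\frac s{r_i}\Big)^{2n}\le C\Big(\frac s\tau\Big)^{2n}.
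\]
Splitting the integral at $\tau$, and using $k\le n$, we find
\[
\int_0^1\min\{k,2\tr\Sigma_s(Y_s)\}\,\frac{ds}s\le C+k\log\frac1\tau\le C(1+|Z|)+k\log\frac1{r_i}+\frac12\log\mu .
\]
Take expectations, and compare \eqref{e:main} with \eqref{e:Hp}. The terms containing $\log(1/r_i)$ cancel, leaving $\frac12\log\mu\le C(1+\Gamma)$. This proves Theorem \ref{t:packing}.\qed

\section{Proof of Theorem \ref{t:rect}: Rectifiability}\label{s:rect}

By Theorem \ref{t:packing}, for $r\le\rho$ a maximal $r$-separated subset of $E$ has at most $e^{C(1+\Gamma)}(\rho/r)^k$ points. The $r$-balls about these points cover $E$, and letting $r\to0$ proves (1). If $k=0$ then $E$ is finite and nothing more is needed. So let $k\ge1$.

If $|x-y|\le s$ then $B_s(x)\subseteq B_{2s}(y)$. Integrating $A_z(y-x)\le2A_z(z-x)+2A_z(z-y)$ over $B_s(x)$ gives
\begin{equation}\label{e:twopoint}
Q_{x,s}(y-x)\le2^{n+1}s^2\big(R_{2s}(x)+R_{2s}(y)\big)\qquad\text{if }|x-y|\le s .
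\end{equation}

\subsection{Stretching and Lipschitz Graphs}

\begin{lemma}\label{l:graph}
Let $\lambda\ge4$ and $0\in F\subseteq\overline B_1(0)$. Suppose that each $x\in F$ is $k$-nondegenerate at all scales in $(0,4]$ and satisfies $R(x)\le2^{-n-2}\lambda^{-n}$. Then there is a Lipschitz graph $G$ over a subset of a $k$-plane such that $\cH^k(F\setminus G)\le C/\lambda$.
\end{lemma}

\begin{proof}
By \eqref{e:nondeg} and \eqref{e:twopoint},
\begin{equation}\label{e:flat}
\dist(y-x,L_{x,s})\le s/\lambda\qquad\text{if }x,y\in F\text{ and }|x-y|\le s\le4 .
\end{equation}
Let $P$ be the orthogonal projection onto $L_{0,1}^\perp$, and let $T\equiv\mathrm{Id}+(\lambda-1)P$. Then $|v|\le|Tv|\le\lambda|v|$ and $\lambda|Pv|\le|Tv|$. By \eqref{e:flat} with $x=0$ and $s=1$, we have $TF\subseteq\overline B_2(0)$.

\emph{Step 1: the stretched set satisfies the packing estimate.} Define a new field by $\tilde A_{Tz}(Tv)\equiv\lambda^n(\det T)^{-1}A_z(v)$. For $x\in F$, a change of variables gives
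\[
\tilde R(Tx)=\lambda^n\int\frac{A_z(z-x)}{|T(z-x)|^n}\,dz\le\lambda^nR(x)\le1 .
\]
Since $TB_{s/\lambda}(x)\subseteq B_s(Tx)$, for $s\le4$ we also have
\[
\tilde Q_{Tx,s}(Tv)\ge\lambda^2Q_{x,s/\lambda}(v)\ge\lambda^2\dist(v,L_{x,s/\lambda})^2\ge\dist(Tv,TL_{x,s/\lambda})^2 .
\]
So Theorem \ref{t:packing} applies to finite subsets of $TF$ with $\rho=4$ and $\Gamma=1$, whatever the value of $\lambda$.

\emph{Step 2: a steep chord gives a ball of small mass.} Let
\[
G\equiv\{x\in F:\ |P(y-x)|\le\tfrac12|y-x|\text{ for all }y\in F\}.
\]
This is a Lipschitz graph over a subset of $L_{0,1}$. For $x\in F\setminus G$ choose $v\in F-x$ with $|Pv|>|v|/2$, and set
\[
s=s_x\equiv|v|\le2,\qquad F_x\equiv\{y\in F:\ |Ty-Tx|\le s_x\}.
\]
We claim that
\begin{equation}\label{e:light}
\cH^k(F_x)\le Cs_x^k/\lambda .
\end{equation}
Let $e=Pv/|Pv|$, and let $e'$ be the orthogonal projection of $e$ onto $L'\equiv L_{x,s}$. Every $w\in\R^n$ satisfies $|\langle w,e-e'\rangle|\le\dist(w,L')$. For $w=v$, \eqref{e:flat} gives $\langle v,e'\rangle\ge s/2-s/\lambda\ge s/4$, so $|e'|\ge1/4$. If $w=y-x$ with $y\in F_x$, then
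\[
|w|\le s,\qquad\dist(w,L')\le s/\lambda,\qquad|\langle w,e'\rangle|\le|Pw|+s/\lambda\le2s/\lambda .
\]
Hence $w$ lies within $9s/\lambda$ of the $(k-1)$-dimensional space $L'\cap(e')^\perp$. It follows that $F_x$ is covered by $C\lambda^{k-1}$ balls of radius $s/\lambda$. By part (1) of the theorem, each of them meets $F$ in measure at most $C(s/\lambda)^k$. This proves \eqref{e:light}.

\emph{Step 3: conclusion.} The $5r$-covering lemma provides countably many $x_i\in F\setminus G$ such that the balls $\overline B_{s_{x_i}/5}(Tx_i)$ are disjoint and the sets $F_{x_i}$ cover $F\setminus G$. Step 1, applied to finite subfamilies, gives $\sum s_{x_i}^k\le C$. Summing \eqref{e:light} finishes the proof.
\end{proof}

\subsection{Completion of the Proof}

The functions $R_s$ and $R$ are lower semicontinuous by Fatou's lemma. The form $Q_{x,s}$ is continuous in $x$, and the Grassmannian is compact. So the hypotheses pass to the closure of $E$, and we may assume that $E$ is compact.

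On $E$ we have $R_s\to0$ pointwise as $s\to0$, and $\cH^k(E)<\infty$. By Egorov's theorem, $E$ is the union of a null set and countably many compact sets $F$ on each of which $R_s\to0$ uniformly. It suffices to prove (2) and (3) for one such $F$.

Suppose that $F$ is not rectifiable, and let $F'\subseteq F$ be given by (F2). By (F1) there are $x\in F'$ and arbitrarily small $t$ with $\cH^k(F'\cap B_t(x))\ge ct^k$. Set $A$ equal to zero outside $B_{5t}(x)$. For $y\in B_t(x)$ this leaves $Q_{y,s}$ unchanged when $s\le4t$, and the new $R(y)$ is at most the old $R_{6t}(y)$. Given $\lambda\ge4$, Lemma \ref{l:graph} therefore applies to $t^{-1}(F'\cap B_t(x)-x)$ once $t$ is small. The graph $G$ meets this set in a null set, so $c\le C/\lambda$. For large $\lambda$ this is false, and (2) follows.

Finally, let $x\in F$ and $V$ be as in (F3), and let $v\in V$ with $|v|<1$. Choose $y_s\in F$ such that $v_s\equiv(y_s-x)/s\to v$ as $s\to0$. For small $s$, \eqref{e:twopoint} gives $Q_{x,s}(v_s)\le2^{n+2}\sup_FR_{2s}\to0$. If $\tr Q_{x,s}$ is bounded, then
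\[
Q_{x,s}(v)\le2Q_{x,s}(v_s)+2|v-v_s|^2\tr Q_{x,s}\to0 .
\]
By homogeneity this proves (3).\qed

\section{Symmetry and Gradient Bounds}\label{s:symmetry}

We return to a stationary harmonic map satisfying \eqref{e:bounds}, and show that its quantitative strata satisfy the hypotheses of Section \ref{s:euclid}. For a subspace $V$ with orthonormal basis $(e_j)$, write $|\nabla_Vg|^2=\sum|dg(e_j)|^2$ and $\tr_VQ=\sum Q(e_j)$.

\subsection{A Poincar\'e Inequality}

We state the next lemma for the intrinsic distance $d_N$, which dominates the Euclidean one.

\begin{lemma}\label{l:poincare}
Let $g\in W^{1,2}(B_2(0),N)$, and let $V\subseteq\R^n$ be a $(k+1)$-dimensional subspace. There is a map $h:\R^n\to N$, which is $(k+1)$-symmetric with respect to $V$, such that
\[
\int_{B_1}d_N(g,h)^2\le C(n)\int_{B_2}\big(|\nabla_Vg|^2+|dg_w(w)|^2\big)\,dw .
\]
\end{lemma}

\begin{proof}
Let $D$ denote the integral on the right, and let $m=n-k-1$. Suppose first that $m\ge1$. Write a uniform random point of the cylinder $(V\cap B_1)\times(V^\perp\cap B_1)$ as $w=v+\tau\omega$, with $v\in V$, $\omega\in V^\perp$ and $|\omega|=1$. The cylinder lies between $B_1$ and $B_2$. The variables $v,\tau,\omega$ are independent, and $\tau$ has density $m\tau^{m-1}$ on $(0,1)$. Let $(v',\tau')$ be an independent copy of $(v,\tau)$.

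Integration along segments parallel to $V$, as in the usual proof of the Poincar\'e inequality on a ball, gives
\[
\E\,d_N\big(g(v+\tau\omega),g(v'+\tau\omega)\big)^2\le C(n)D .
\]
For the radial direction we use Hardy's inequality
\[
\int_0^1\Big(\int_\tau^1\zeta\Big)^2\tau^{m-1}d\tau\le\frac4{m^2}\int_0^1(\tau\zeta(\tau))^2\,\tau^{m-1}d\tau,
\qquad\zeta(\tau)=|dg_{v'+\tau\omega}(\omega)| .
\]
At the point $w'=v'+\tau\omega$ we have $\tau\zeta(\tau)\le|dg_{w'}(w')|+|\nabla_Vg|$. Hence
\[
\E\,d_N\big(g(v'+\tau\omega),g(v'+\tau'\omega)\big)^2\le\E\Big(\int_\tau^1\zeta+\int_{\tau'}^1\zeta\Big)^2\le C(n)D .
\]
By the triangle inequality and Fubini's theorem, some fixed value of $(v',\tau')$ satisfies
\[
\E\,d_N\big(g(v+\tau\omega),g(v'+\tau'\omega)\big)^2\le C(n)D.
\]
Define $h(v+\tau\omega)\equiv g(v'+\tau'\omega)$ for all $v\in V$ and $\tau>0$, and let $h$ be constant on $V$. If $m=0$, only the first step is needed, and $h$ is the constant $g(v')$.
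\end{proof}

\subsection{Coordinates}

The curvature of $M$ is absorbed by a choice of chart. Fix $q\in B_1(p)$ and an orthonormal basis $(e_j)$ of $T_qM$. On $B_{\rho_0}(q)$ define $\phi=(\phi^1,\dots,\phi^n)$ by
\[
\phi^j\equiv2\rho_0-d\big(\exp_q(2\rho_0e_j),\,\cdot\,\big).
\]
Then $\nabla\phi^j(q)=e_j$, and $|\nabla^2\phi|\le C$ by Hessian comparison. Let $\rho\le\rho_0/12$ and $U\equiv B_{3\rho}(q)$. For $x,z\in U$, Taylor's formula along the geodesic from $z$ to $x$ gives
\begin{equation}\label{e:taylor}
\big|\phi(z)-\phi(x)-d\phi_z(\xi_x(z))\big|\le C\,d(x,z)^2 .
\end{equation}
Moreover $d\phi_z$ is within $C\rho$ of an isometry. We can therefore fix $\rho=\rho(n,K_M)$ so that $\phi|_U$ is a $2$-bi-Lipschitz diffeomorphism onto its image.

Let $\hat f\equiv f\circ(\phi|_U)^{-1}$. For a number $\delta>0$ chosen below, define
\[
A_z(v)\equiv\delta^{-1}|d\hat f_z(v)|^2\quad\text{for }z\in\phi(U),\qquad A_z\equiv0\quad\text{otherwise}.
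\]
For $x\in B_\rho(q)$, \eqref{e:mono} and \eqref{e:taylor} give
\begin{equation}\label{e:Rbound}
R(\phi(x))+\sup_{s\le4\rho}\tr Q_{\phi(x),s}\le C\Lambda/\delta\equiv\Gamma .
\end{equation}

We must also compare $\phi$ with normal coordinates at $x$. Let $\chi=\phi\circ\exp_x$, so that $f_x=\hat f\circ\chi$. By the Jacobi equation, $d(\exp_x)_w$ differs from parallel transport by at most $C|w|^2$. With $|\nabla^2\phi|\le C$ this gives $|d\chi_w-d\phi_x|\le C|w|$ for $|w|<2\rho$. Also $\chi(B_{2t}(0))\subseteq B_{4t}(\phi(x))\cap\phi(U)$ for $t\le\rho$. Thus, for any subspace $V\subseteq\R^n$ and $V'\equiv(d\phi_x)^{-1}V$, the chain rule and \eqref{e:mono} give
\begin{equation}\label{e:transfer}
t^{2-n}\int_{B_{2t}(0)}|\nabla_{V'}f_x|^2\le C\delta\tr_VQ_{\phi(x),4t}+C\Lambda t^2\qquad\text{for }x\in B_\rho(q),\ t\le\rho .
\end{equation}

\subsection{Nondegeneracy on the Strata}

\begin{proposition}\label{p:nondeg}
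There is $C_1=C_1(n,K_M)$ such that the following holds with
\[
\gamma\equiv e^{-C_1(2+\Lambda/\epsilon)},\qquad\delta\equiv\epsilon\gamma^n .
\]
If $x\in S^k_{\epsilon,r}(f)\cap B_\rho(q)$, then $\phi(x)$ is $k$-nondegenerate at every scale $s$ with $4r/\gamma\le s\le4\rho$.
\end{proposition}

\begin{proof}
Order the eigenvalues of $Q_{\phi(x),s}$ increasingly. If the $(k+1)$-st is at least $1$, the span of the first $k$ eigenvectors satisfies \eqref{e:nondeg}. Otherwise the span $V$ of the first $k+1$ eigenvectors has $\tr_VQ_{\phi(x),s}\le n$, and we will reach a contradiction.

Let $t\in[\gamma s/4,s/4]\subseteq[r,\rho]$. Then $Q_{\phi(x),4t}\le(s/4t)^nQ_{\phi(x),s}$, and $B_t(x)$ is not $(k+1,\epsilon)$-symmetric. Apply Lemma \ref{l:poincare} to $f_x(t\,\cdot)$ and $V'$, and then use \eqref{e:transfer}. With $W_t$ as in \eqref{e:W}, this yields
\[
\epsilon\le C\,W_t(x)+C\delta\,(s/4t)^n .
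\]
Integrate against $dt/t$ over $[\gamma s/4,s/4]$. By \eqref{e:W},
\[
\epsilon\log(1/\gamma)\le C_1(\Lambda+\delta\gamma^{-n}),
\]
where $C_1$ depends only on $n$ and $K_M$, and not on $\gamma$ or $\delta$. For the stated $\gamma$ and $\delta$ this reads $C_1(\Lambda+2\epsilon)\le C_1(\Lambda+\epsilon)$, which is false.
\end{proof}

With these choices $\Gamma$ and $\gamma^{-n}$ are at most $e^{C(1+\Lambda/\epsilon)}$. Hence $C\gamma^{-n}e^{C(1+\Gamma)}$ is bounded by a constant of the form \eqref{e:constant}.

\section{Proof of Main Theorems for Stationary Harmonic Maps}

By volume comparison, $B_1(p)$ is covered by at most $C$ balls $B_\rho(q)$ with $q\in B_1(p)$. It is enough to treat the part of each stratum in one such ball. Its image under $\phi$ has diameter at most $4\rho$.

\subsection{Proof of Theorem \ref{t:volume}}

Let $r'=4r/\gamma$. If $r'>4\rho$, the volume in question is at most $\Vol(B_2(p))\le C\gamma^{-n}r^{n-k}$. Otherwise, take a maximal $r'$-separated subset of $\phi(S^k_{\epsilon,r}\cap B_\rho(q))$. By \eqref{e:Rbound}, Proposition \ref{p:nondeg} and Theorem \ref{t:packing}, it has at most $e^{C(1+\Gamma)}(4\rho/r')^k$ points. The balls of radius $3r'$ about their preimages cover $B_r(S^k_{\epsilon,r}\cap B_\rho(q))$. The volume of this set is therefore at most
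\[
Ce^{C(1+\Gamma)}(r')^{n-k}\le C\gamma^{-n}e^{C(1+\Gamma)}r^{n-k},
\]
as required.\qed

\subsection{Proof of Theorem \ref{t:eps}}

The volume bound follows from $S^k_\epsilon\subseteq S^k_{\epsilon,r}$. By Proposition \ref{p:nondeg}, every point of $E\equiv\phi(S^k_\epsilon\cap B_\rho(q))$ is $k$-nondegenerate at all scales in $(0,4\rho]$. As $\phi$ is bi-Lipschitz, \eqref{e:Rbound} and Theorem \ref{t:rect} give the measure bound in (1), and (3).

For (2), consider finitely many of the balls with centers in $B_\rho(q)$. A single ball contributes at most $1$. If there are several, then $r_i\le d(x_i,x_j)\le2\rho$ for $j\ne i$, and Theorem \ref{t:packing} applies to the points $\phi(x_i)$ with radii $r_i/2$.

For (4), combine \eqref{e:Rbound}, Theorem \ref{t:rect}(3) and \eqref{e:transfer}. At $\cH^k$-a.e.\ $x\in S^k_\epsilon\cap B_\rho(q)$ they give a $k$-plane $V'\subseteq T_xM$ with
\[
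\lim_{t\to0}\ t^{2-n}\int_{B_{2t}(0)}|\nabla_{V'}f_x|^2=0 .
\]
So every tangent map at $x$ is invariant under $V'$, and hence is $k$-symmetric with respect to $V'$. If a second $k$-plane had this property, the tangent maps at $x$ would be invariant under the sum of the two planes, and so would be $(k+1)$-symmetric. By $L^2$ convergence some small ball about $x$ would then be $(k+1,\epsilon)$-symmetric, contrary to $x\in S^k_\epsilon$.\qed

\subsection{Proof of Theorem \ref{t:classical}}

It suffices to check the standard inclusion $S^k\subseteq\bigcup_{i\ge1}S^k_{1/i}$. Suppose that $x\in B_1(p)$ lies in none of the sets on the right. Then for each $i$ some ball $B_{s_i}(x)$ is $(k+1,1/i)$-symmetric, with a comparison map $h_i$. Note that if $(k+1)$-symmetric maps converge in $L^2$ on a ball about $0$, then by homogeneity they converge in $L^2_{loc}$. The limit is $(k+1)$-symmetric, by compactness of the Grassmannian.

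If $\inf s_i=0$, then along a subsequence $f_x(s_i\,\cdot)$ converges to a tangent map $g$, and $h_i\to g$ in $L^2(B_1)$. Since $g$ is homogeneous, it is $(k+1)$-symmetric. If $\inf s_i>0$, then $h_i\to f_x$ in $L^2$ on a fixed ball. So $f_x$ agrees near $0$ with a $(k+1)$-symmetric map, which is then its tangent map. In both cases $x\notin S^k$.\qed

\section{Proof of the Main Theorem for Minimizing Harmonic Maps}

The deduction of Theorem \ref{t:min} is that of \cite{CN13,NV17}. Take $\epsilon_0$ and $s_0$ from Theorem \ref{t:epsreg}, and put $\epsilon=c\,s_0^n\epsilon_0\le\epsilon_0$. If $c$ is small, then whenever $x\in B_1(p)$, $2s_0\le s<1$ and $B_s(x)$ is $(n-2,\epsilon)$-symmetric, the ball $B_{2s_0}(x)$ is $(n-2,\epsilon_0)$-symmetric.

Let $r\le s_0$ and $x\in B_1(p)\setminus S^{n-3}_{\epsilon,2r}$. Then $B_{2s}(x)$ is $(n-2,\epsilon_0)$-symmetric for some $s\in[r,s_0]$, so $r_f(x)\ge r$. Therefore
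\[
\{x\in B_1(p):r_f(x)<r\}\subseteq S^{n-3}_{\epsilon,2r}(f),\qquad S(f)\cap B_1(p)\subseteq S^{n-3}_\epsilon(f).
\]
Theorems \ref{t:volume} and \ref{t:eps} now give the rectifiability, the measure bound, and the volume bound for $r\le s_0$. For $r>s_0$ the volume bound is trivial. The remaining assertions follow from $r_f(x)\le d(x,S(f))$ and $|\nabla f|(x)\le r_f(x)^{-1}$.\qed

\begin{remark}
The weak $L^{3/2}$ bound for $\nabla^2f$ in \cite{NV17} follows from Theorem \ref{t:min} and the interior elliptic estimate $|\nabla^2f|\le Cr_f^{-2}$. The minimizer $x/|x|$ from $B_2\subseteq\R^3$ to $S^2$ shows that weak $L^3$ cannot be improved to $L^3$.
\end{remark}

\begin{thebibliography}{GWSV11}

\bibitem[AFP00]{AFP00} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem[AT15]{AT15} J.~Azzam and X.~Tolsa, Characterization of $n$-rectifiability in terms of Jones' square function: Part II, \emph{Geom. Funct. Anal.} \textbf{25} (2015), 1371--1412.

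\bibitem[BE85]{BE85} D.~Bakry and M.~\'Emery, Diffusions hypercontractives, \emph{S\'eminaire de Probabilit\'es XIX}, Lecture Notes in Math. \textbf{1123}, Springer, 1985, 177--206.

\bibitem[CN13]{CN13} J.~Cheeger and A.~Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, \emph{Comm. Pure Appl. Math.} \textbf{66} (2013), 965--990.

\bibitem[Cos85]{Cos85} M.~Costa, A new entropy power inequality, \emph{IEEE Trans. Inform. Theory} \textbf{31} (1985), 751--760.

\bibitem[ENV25]{ENV25} N.~Edelen, A.~Naber and D.~Valtorta, Quantitative Reifenberg theorem for measures, \emph{Math. Z.} \textbf{310} (2025), Paper No.~45.

\bibitem[Eld13]{Eld13} R.~Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} \textbf{23} (2013), 532--569.

\bibitem[GSV05]{GSV05} D.~Guo, S.~Shamai and S.~Verd\'u, Mutual information and minimum mean-square error in Gaussian channels, \emph{IEEE Trans. Inform. Theory} \textbf{51} (2005), 1261--1282.

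\bibitem[GWSV11]{GWSV11} D.~Guo, Y.~Wu, S.~Shamai and S.~Verd\'u, Estimation in Gaussian noise: properties of the minimum mean-square error, \emph{IEEE Trans. Inform. Theory} \textbf{57} (2011), 2371--2385.

\bibitem[Koi26]{Koi26} R.~Koirala, Parabolic rectifiable Reifenberg for measures, arXiv:2610.35809.

\bibitem[Mat95]{Mat95} P.~Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem[Mi\'s18]{Mis18} M.~Mi\'skiewicz, Discrete Reifenberg-type theorem, \emph{Ann. Acad. Sci. Fenn. Math.} \textbf{43} (2018), 3--19.

\bibitem[Nab18]{Nab18} A.~Naber, Lecture notes on rectifiable Reifenberg for measures, arXiv:1812.07564.

\bibitem[NV17]{NV17} A.~Naber and D.~Valtorta, Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps, \emph{Ann. of Math. (2)} \textbf{185} (2017), 131--227; arXiv:1504.02043.

\bibitem[NV18]{NV18} A.~Naber and D.~Valtorta, Stratification for the singular set of approximate harmonic maps, \emph{Math. Z.} \textbf{290} (2018), 1415--1455.

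\bibitem[Pri83]{Pri83} P.~Price, A monotonicity formula for Yang--Mills fields, \emph{Manuscripta Math.} \textbf{43} (1983), 131--166.

\bibitem[SU82]{SU82} R.~Schoen and K.~Uhlenbeck, A regularity theory for harmonic maps, \emph{J. Differential Geom.} \textbf{17} (1982), 307--335.

\bibitem[Sim95]{Sim95} L.~Simon, Rectifiability of the singular set of energy minimizing maps, \emph{Calc. Var. Partial Differential Equations} \textbf{3} (1995), 1--65.

\bibitem[Sta59]{Sta59} A.~J.~Stam, Some inequalities satisfied by the quantities of information of Fisher and Shannon, \emph{Information and Control} \textbf{2} (1959), 101--112.

\bibitem[Vil00]{Vil00} C.~Villani, A short proof of the ``concavity of entropy power'', \emph{IEEE Trans. Inform. Theory} \textbf{46} (2000), 1695--1696.

\bibitem[WV11]{WV11} Y.~Wu and S.~Verd\'u, MMSE dimension, \emph{IEEE Trans. Inform. Theory} \textbf{57} (2011), 4857--4879.

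\end{thebibliography}

\end{document}
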